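\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\NN{{\mathbb{N}}}
\newcommand\ZZ{{\mathbb{Z}}}
\newcommand\TT{{\mathbb{T}}}
\newcommand\CC{{\mathbb{C}}}
\newcommand\cF{{\mathcal{F}}}
\newcommand\cP{{\mathcal{P}}}
\newcommand\eps{\varepsilon}

\begin{document}

\title{Sharp separation of the classes $\Lambda(p)$ as $p$ tends to zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $\eps>0$ and all sufficiently small $p$, there is a
$\Lambda(p)$ set of integers which is not a $\Lambda((1+\eps)p)$ set. The
exponents $p\le2$ for which no such set exists have logarithmic measure
$O(\eps^{-1}\log(2/\eps))$.

The sets are assembled from spectra of homogeneous polynomials whose
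differences generate lattices without short vectors. The proof combines
subharmonicity in the polydisc with the behaviour of these spectra under the
formation of sumsets.
\end{abstract}

\maketitle

\section{Introduction}

Our aim is to show that, near $p=0$, Rudin's classes $\Lambda(p)$ distinguish
any two exponents whose ratio is bounded away from one.

A set $E\subset\ZZ$ is a $\Lambda(p)$ set, $0<p<\infty$, if for some $r\in(0,p)$
and some constant $C$
\begin{equation}\label{Lambda}
\|f\|_p\le C\|f\|_r
\end{equation}
for all trigonometric polynomials $f$ with spectrum in $E$. The property
becomes stronger as $p$ increases, and we call
$$
p(E):=\sup\{p:\ E \text{ is a $\Lambda(p)$ set}\}
$$
the critical exponent of $E$. Rudin \cite{Rudin} introduced these sets and
asked which of the classes $\Lambda(p)$ are distinct.

Above $2$ they all are. Rudin showed that each even integer $p\ge4$ is a
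critical exponent, and Bourgain \cite{Bourgain} obtained every $p>2$ by a random
selection; other proofs are in \cite{Talagrand} and \cite{BIK}. Below $2$ the
picture is different. Bachelis and Ebenstein \cite{BE} proved that a
$\Lambda(p)$ set with $p<2$ is automatically a $\Lambda(p')$ set for some
$p'>p$; see also \cite{Hare1}, and \cite[\S6]{Blei} for a survey. It is also
known that no $\Lambda(p)$ set contains parallelepipeds of arbitrarily large
dimension \cite{FP}, \cite{Hare2}. These results do not say how large a gain
$p'/p$ can be guaranteed independently of the set.

We treat this question for small exponents. There $L^p$ is not locally convex,
so that \eqref{Lambda} has no direct dual formulation. We show that the
guaranteed gain $p'/p$ tends to one with $p\to0$.

Let $\NN=\{0,1,2,\dots\}$ and let $\TT$ be the unit circle. For $\xi\in\ZZ^m$ we
write $|\xi|=|\xi_1|+\dots+|\xi_m|$ and $z^\xi=z_1^{\xi_1}\cdots z_m^{\xi_m}$.
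If $A\subset\ZZ^m$, we denote by $L(A)$ the subgroup generated by $A-A$. The
simplest spectrum of the kind we need is the set of the unit vectors of $\ZZ^m$,
for which \eqref{Lambda} is Khintchine's inequality. Its elements all have the
same length, and no nonzero element of $L(A)$ is shorter. We relax the second
feature by a constant factor.

\begin{definition}\label{code}
Let $t\ge1$. A finite nonempty set $A\subset\NN^m$, with $m\ge1$ arbitrary, is
called a $t$-code of weight $w$ if $w$ is a positive integer and
\begin{itemize}
\item[(i)] $|\xi|=w$ for every $\xi\in A$;
\item[(ii)] $|\eta|\ge w/t$ for every $\eta\in L(A)\setminus\{0\}$.
\end{itemize}
\end{definition}

The set $E_t$ in the following statement is a union of copies of all the
$t$-codes.

\begin{theorem}\label{main}
There are a constant $\alpha\in[2,512]$ and sets $E_t\subset\NN$, $t\ge1$, such
that
\begin{equation}\label{asymptotics}
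\lim_{t\to+\infty}t\,p(E_t)=\alpha\,.
\end{equation}
Moreover, for $0<\eps\le1$ let $X_\eps$ be the set of those $p\in(0,2]$ for
which every $\Lambda(p)$ set of integers is a $\Lambda((1+\eps)p)$ set. Then
\begin{itemize}
\item[(a)] there is $p_0(\eps)>0$ such that $X_\eps\cap(0,p_0(\eps))=\emptyset$;
\item[(b)] $X_\eps$ has outer measure at most $C\eps^{-1}\log(2/\eps)$ with
respect to $dp/p$, where $C$ is an absolute constant.
\end{itemize}
\end{theorem}

The theorem is an asymptotic answer to Rudin's question, and it falls short of
a complete one: we do not prove that $\Lambda(p)\ne\Lambda(p')$ for every
prescribed pair $p<p'\le2$.

The proof rests on three facts. First, if $u$ has its spectrum in a $t$-code,
then $|u|^s$ is a subsolution for the Poisson semigroup for every $s>0$, and
(ii) gives a spectral gap. This yields $p(E_t)\ge2/t$. Deducing moment
inequalities from a semigroup goes back to Bonami \cite{Bonami}, and the use of
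analyticity to reach small exponents to Weissler \cite{Weissler} and Janson
\cite{Janson}; see \cite{Bayart} for homogeneous polynomials on the polytorus.
Second, a counting argument shows that $p(E_t)$ is finite for some $t$. Third,
taking $k$-th powers gives $p(E_{kt})\le p(E_t)/k$. The bounds obtained from the
first two facts differ by a large constant factor. We remove this factor,
without computing any critical exponent, by working with all $t$-codes at once
and arguing as in Fekete's lemma on subadditive sequences \cite{Fekete}.

In the last section we comment on what the method leaves undecided.

All norms are taken with respect to probability measures. The letter $C$ denotes
a positive constant whose value may change at each occurrence.

\section{Codes and the Poisson semigroup}

Let $\cP_t$ be the class of all polynomials
$$
u(z)=\sum_{\xi\in A}\widehat u(\xi)z^\xi\,,\qquad z\in\TT^m\,,
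$$
where $A\subset\NN^m$ is any $t$-code and $m$ is arbitrary. Clearly
$\cP_t\subset\cP_{t'}$ for $t\le t'$. We begin with some operations on codes.

\begin{lemma}\label{operations}
Let $t\ge1$ and let $k$ be a positive integer.
\begin{itemize}
\item[(i)] If $A$ is a $t$-code of weight $w$, then the sumset $A+\dots+A$, with
$k$ summands, is a $kt$-code of weight $kw$.
\item[(ii)] If $A$ is a $t$-code of weight $w$, then the dilate
$\{k\xi:\xi\in A\}$ is a $t$-code of weight $kw$.
\item[(iii)] Let $A_j\subset\NN^{m_j}$, $j=1,\dots,J$, be $t$-codes of the same
weight $w$, regarded as subsets of $\NN^{m_1}\times\dots\times\NN^{m_J}$ by
setting the other coordinates equal to zero. Then their union is a $t$-code of
weight $w$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The length is additive on $\NN^m$, so the elements of the sumset have length
$kw$. Their differences lie in $L(A)$, whose nonzero elements have length at
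least $w/t=kw/(kt)$.

(ii) All lengths are multiplied by $k$.

(iii) Let $A$ be the union and let $\eta=(\eta^1,\dots,\eta^J)$ be a nonzero
element of $L(A)$. Then $\eta^j=\sum_{\xi\in A_j}c_\xi\,\xi$ with integers
$c_\xi$. Set $c_j=\sum_{\xi\in A_j}c_\xi$. The coordinates of $\eta^j$ add up to
$c_jw$. Hence, if some $c_j$ is nonzero, $|\eta|\ge w\ge w/t$. If all the $c_j$
vanish, then $\eta^j\in L(A_j)$ for every $j$. One of the $\eta^j$ is nonzero,
and again $|\eta|\ge w/t$.
\end{proof}

The next estimate is uniform in the dimension and in the weight.

\begin{proposition}\label{gap}
If $u\in\cP_t$ and $0<s<1/t$, then
\begin{equation}\label{reverse}
\|u\|_{2s}\le(1-st)^{-\frac1{2s}}\,\|u\|_s\,.
\end{equation}
\end{proposition}

\begin{proof}
Let $u$ have its spectrum in the $t$-code $A\subset\NN^m$ of weight $w$, and set
$v=|u|^s$ on $\TT^m$.

Let $h\in\TT^m$ belong to the annihilator of $L(A)$. Then $h^\xi$ takes the same
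value for all $\xi\in A$, so that $v(hz)=v(z)$. A subgroup of $\ZZ^m$ is the
annihilator of its annihilator. It follows that $\widehat v$ is supported in
$L(A)$, and in particular
\begin{equation}\label{nolow}
\widehat v(\eta)=0\qquad\text{if}\quad 0<|\eta|<w/t\,.
\end{equation}

For $0<\rho<1$ let $P_\rho$ be the Poisson operator on $\TT^m$, whose Fourier
multiplier is $\rho^{|\eta|}$. Since $A\subset\NN^m$, the function $u$ is a
holomorphic polynomial on $\CC^m$. Therefore $|u|^s$ is continuous and is
subharmonic in each variable. Majorizing it by its Poisson integral in one
variable after the other, and recalling that $u$ is homogeneous of degree $w$,
we obtain
$$
\rho^{sw}\,v(z)=|u(\rho z)|^s\le P_\rho v(z)\,,\qquad z\in\TT^m\,.
$$
We multiply by $v\ge0$ and integrate. Since $\widehat v(0)=\|v\|_1$, Parseval's
identity and \eqref{nolow} give
$$
\rho^{sw}\|v\|_2^2\le\sum_{\eta}\rho^{|\eta|}\,|\widehat v(\eta)|^2
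\le\|v\|_1^2+\rho^{w/t}\big(\|v\|_2^2-\|v\|_1^2\big)\,,
$$
that is,
$$
\frac{\rho^{sw}-\rho^{w/t}}{1-\rho^{w/t}}\;\|v\|_2^2\le\|v\|_1^2\,.
$$
As $\rho\to1$ the fraction tends to $1-st$. Since $\|v\|_2^2=\|u\|_{2s}^{2s}$
and $\|v\|_1^2=\|u\|_s^{2s}$, this is \eqref{reverse}.
\end{proof}

\section{Some auxiliary results}

\subsubsection*{The critical exponent of a class of functions}

Let $\cF$ be a class of bounded measurable functions, each defined on some
probability space. We say that $\cF$ is of type $\Lambda(p)$ if there are
$r\in(0,p)$ and $C$ such that \eqref{Lambda} holds for all $f\in\cF$. The
following observation is due to Rudin \cite{Rudin}; we include the short proof.

\begin{lemma}\label{Holder}
Suppose that $\cF$ is of type $\Lambda(p)$. Then \eqref{Lambda} holds on $\cF$
for every $r\in(0,p)$, with a constant depending on $r$. Moreover, $\cF$ is of
type $\Lambda(p')$ for every $p'\in(0,p)$.
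\end{lemma}

\begin{proof}
Assume that $\|f\|_p\le C\|f\|_{r_0}$ on $\cF$. If $r\ge r_0$ there is nothing
to prove. If $r<r_0$, write $1/r_0=\theta/r+(1-\theta)/p$ with $0<\theta<1$.
H\"older's inequality gives $\|f\|_p\le C\|f\|_r^\theta\|f\|_p^{1-\theta}$,
whence $\|f\|_p\le C^{1/\theta}\|f\|_r$. For the last assertion take $r<p'$ and
use $\|f\|_{p'}\le\|f\|_p$.
\end{proof}

We set
$$
q(t):=\sup\{p:\ \cP_t\text{ is of type }\Lambda(p)\}\,,\qquad t\ge1\,.
$$

\begin{lemma}\label{qproperties}
The function $q:[1,+\infty)\to(0,+\infty]$ is nonincreasing and satisfies
\begin{equation}\label{lower}
q(t)\ge\frac2t
\end{equation}
and
\begin{equation}\label{powers}
q(kt)\le\frac{q(t)}k\,,\qquad k=1,2,\dots
\end{equation}
\end{lemma}

\begin{proof}
Monotonicity holds because the classes $\cP_t$ increase with $t$, and
\eqref{lower} follows from Proposition \ref{gap}. Suppose now that $\cP_{kt}$ is
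of type $\Lambda(p)$, and let $u\in\cP_t$. By Lemma \ref{operations}(i),
$u^k\in\cP_{kt}$. Thus, by Lemma \ref{Holder},
$$
\|u\|_{kp}^k=\|u^k\|_p\le C\|u^k\|_{p/2}=C\|u\|_{kp/2}^k\,,
$$
with $C$ independent of $u$. Hence $kp\le q(t)$, and \eqref{powers} follows on
taking the supremum over $p$.
\end{proof}

\subsubsection*{Transference to the integers}

We now place all the $t$-codes in a single set of integers. As usual, we replace
independent variables by rapidly increasing powers of one variable. To cover the
exponents below one, we compare the two functions pointwise on a common
probability space.

\begin{proposition}\label{transference}
For every $t\ge1$ there is a set $E_t\subset\NN$ with $p(E_t)=q(t)$.
\end{proposition}

\begin{proof}
Set $r=1/t\le1$ and $e(x)=e^{2\pi ix}$. The $t$-codes are countably many; list
them as $A_j\subset\NN^{m_j}$, $j=1,2,\dots$, and let $w_j$ be the weight of
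$A_j$. Split the positive integers into consecutive blocks $I_j$ of cardinality
$m_j$, and label the coordinates of $\NN^{m_j}$ by the elements of $I_j$.

The polynomials with spectrum in $A_j$ form a finite dimensional space. On it
$\|\cdot\|_r$ is continuous, homogeneous, and vanishes only at zero. By
compactness there is a constant $C_j$ such that
$\sum_\xi|\widehat u(\xi)|\le C_j\|u\|_r$ on this space. Consequently such
polynomials satisfy
\begin{equation}\label{Lipschitz}
\big|u\big((e(x_i))_{i\in I_j}\big)-u\big((e(y_i))_{i\in I_j}\big)\big|
\le2\pi w_jC_j\,\|u\|_r\,\max_{i\in I_j}|x_i-y_i|
\end{equation}
for all real $x_i,y_i$. Choose integers $D_i\ge2$ with
\begin{equation}\label{choiceD}
2\pi w_jC_j/D_i\le2^{-j-t}\,,\qquad i\in I_j\,.
\end{equation}
Put $M_1=1$ and $M_{i+1}=M_iD_i$, and define
$$
E_t:=\bigcup_{j\ge1}\Big\{\sum_{i\in I_j}M_i\xi_i:\ \xi\in A_j\Big\}\,.
$$
The trigonometric polynomials with spectrum in $E_t$ are exactly the functions
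\begin{equation}\label{fU}
f(x)=U\big(e(M_1x),e(M_2x),\dots\big)\,,\qquad
U(z)=\sum_{j=1}^Ju_j\big((z_i)_{i\in I_j}\big)\,,
\end{equation}
where $J$ is arbitrary and $u_j$ has its spectrum in $A_j$. We claim that
\begin{equation}\label{comparison}
\frac12\,\|U\|_p^r\le\|f\|_p^r\le\frac32\,\|U\|_p^r
\qquad\text{for all }p\ge r\,.
\end{equation}

Each $u_l$ vanishes at the origin, since $w_l\ge1$. Thus $u_j$ is obtained from
$U$ by setting $z_i=0$ for $i\notin I_j$. The sub-mean value inequality for
$|U|^r$ in these variables yields
\begin{equation}\label{blocks}
\|u_j\|_r\le\|U\|_r\,,\qquad j=1,\dots,J\,.
\end{equation}

Let $x$ be uniformly distributed in $[0,1)$ and expand it as
$x=\sum_{i\ge1}d_i/M_{i+1}$, with $d_i\in\{0,\dots,D_i-1\}$. The digits $d_i$
are independent and uniformly distributed. Almost surely, the fractional part
$x_i$ of $M_ix$ lies in $[d_i/D_i,(d_i+1)/D_i]$. Take further random variables
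$\theta_i$, uniformly distributed in $[0,1)$, independent of each other and of
$x$, and set $y_i=(d_i+\theta_i)/D_i$. Then the $y_i$ are independent and
uniformly distributed in $[0,1)$, and $|x_i-y_i|\le1/D_i$. In particular
$$
g:=U\big(e(y_1),e(y_2),\dots\big)
$$
has the same distribution as $U$. By \eqref{Lipschitz}, \eqref{choiceD} and
\eqref{blocks}, almost surely
$$
|f(x)-g|\le\sum_{j=1}^J2^{-j-t}\|u_j\|_r\le2^{-t}\|U\|_r\,.
$$
Since $r\le1$ and $p/r\ge1$, the functional
$\varphi\mapsto\|\varphi\|_p^r=\big\||\varphi|^r\big\|_{p/r}$ is subadditive. As
$tr=1$, we conclude that
$$
\big|\,\|f\|_p^r-\|U\|_p^r\,\big|\le\|f-g\|_p^r\le\frac12\|U\|_r^r
\le\frac12\|U\|_p^r\,,
$$
which proves \eqref{comparison}.

Every element of $\cP_t$ is, after a relabelling of the variables, a function
$U$ as in \eqref{fU}. Conversely, every such $U$ has the same distribution as an
element of $\cP_t$. Indeed, let $w=w_1\cdots w_J$ and replace $z_i$ by
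$z_i^{w/w_j}$ for $i\in I_j$. This substitution preserves Haar measure, and by
parts (ii) and (iii) of Lemma \ref{operations} it turns $U$ into a polynomial
with spectrum in a $t$-code of weight $w$.

We now apply \eqref{comparison} with the exponents $p$ and $r$, together with
Lemma \ref{Holder}. For every $p>r$, we find that $E_t$ is a $\Lambda(p)$ set if
and only if $\cP_t$ is of type $\Lambda(p)$. Since $q(t)\ge2r$ by \eqref{lower},
the two critical exponents coincide.
\end{proof}

\section{Finiteness of the critical exponent}

So far we have not excluded that $q$ is identically $+\infty$. We do so by
producing codes with small sumsets. The lattice is obtained by the averaging
argument familiar from the Gilbert--Varshamov bound in coding theory.

\begin{proposition}\label{finite}
We have $q(128)\le4$.
\end{proposition}

\begin{proof}
Let $m\ge2$. The number of vectors $\eta\in\ZZ^m$ with $|\eta|\le m$ is at most
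$2^m\binom{2m}m\le8^m$. By Bertrand's postulate there is a prime $P$ with
$8^m<P<2\cdot8^m$. If $0<|\eta|\le m$, then $\eta$ is nonzero modulo $P$, so the
congruence $a\cdot\eta\equiv0$ holds for a proportion $1/P$ of the vectors
$a\in(\ZZ/P\ZZ)^m$. Hence $a$ can be chosen so that every nonzero element of
$$
L=\{\eta\in\ZZ^m:\ a\cdot\eta\equiv0\bmod P\}
$$
has length greater than $m$.

We divide the box $\{0,1,\dots,128\}^m$ into classes according to the values of
$|\xi|$ and of $a\cdot\xi\bmod P$. The largest class $A$ satisfies
\begin{equation}\label{sizeA}
\#A\ge\frac{129^m}{2\cdot8^m\,(128m+1)}\,.
\end{equation}
For large $m$ it has more than one element, so the common length $w$ of its
elements is positive. Moreover $w\le128m$ and $L(A)\subset L$. Thus $A$ is a
$128$-code.

Let $u(z)=\sum_{\xi\in A}z^\xi$. The Fourier coefficients of $u^2$ add up to
$(\#A)^2$ and are supported in $\{0,1,\dots,256\}^m$. By the Cauchy--Schwarz
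inequality, $\|u\|_4^4=\|u^2\|_2^2\ge(\#A)^4/257^m$. Together with
\eqref{sizeA} this gives
$$
\frac{\|u\|_4^4}{\|u\|_2^4}\ge\frac{(\#A)^2}{257^m}
\ge\frac1{4(128m+1)^2}\Big(\frac{129^2}{64\cdot257}\Big)^m\,.
$$
Since $129^2=16641>16448=64\cdot257$, the right-hand side is unbounded in $m$.
By Lemma \ref{Holder}, $\cP_{128}$ is not of type $\Lambda(p)$ for any $p\ge4$.
\end{proof}

\section{Separation of the classes}

In this section we prove Theorem \ref{main}. Define
$$
\mu(t):=\inf_{1\le s\le t}s\,q(s)\,,\qquad t\ge128\,.
$$
The function $\mu$ is nonincreasing, and by \eqref{lower} and Proposition
\ref{finite}
\begin{equation}\label{mubounds}
2\le\mu(t)\le512\,.
\end{equation}
We set $\alpha:=\lim_{t\to+\infty}\mu(t)$, so that $\alpha\in[2,512]$.

\begin{lemma}\label{sandwich}
If $0<\delta<1$ and $\delta t\ge128$, then
\begin{equation}\label{twosided}
\mu(t)\le t\,q(t)\le\frac{\mu(\delta t)}{1-\delta}\,.
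\end{equation}
\end{lemma}

\begin{proof}
The first inequality is part of the definition of $\mu$. For the second, let
$1\le s\le\delta t$ and let $k\ge1$ be the integer part of $t/s$. Then
$(1-\delta)t\le t-s\le ks\le t$. By Lemma \ref{qproperties},
$$
q(t)\le q(ks)\le\frac{s\,q(s)}{ks}\le\frac{s\,q(s)}{(1-\delta)t}\,.
$$
It remains to take the infimum over $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $E_t$ be the sets given by Proposition \ref{transference}, so that
$p(E_t)=q(t)$. Letting first $t\to+\infty$ and then $\delta\to0$ in
\eqref{twosided}, we obtain \eqref{asymptotics}.

Now fix $\eps\in(0,1]$ and put $\delta=\eps/5$. Since $\delta<1/3$, we have
\begin{equation}\label{delta}
\frac{(1+\delta)^2}{1-\delta}<1+5\delta=1+\eps\,.
\end{equation}
For $0<p\le\delta/128$ set
$$
\Delta(p):=\log\mu(\delta/p)-\log\mu(512/p)\ge0\,.
$$
We claim that
\begin{equation}\label{criterion}
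\Delta(p)\le\log(1+\delta)\quad\Longrightarrow\quad p\notin X_\eps\,.
\end{equation}
Assume the inequality on the left, and let
$$
b=\mu(512/p)\,,\qquad t=\frac b{(1+\delta)p}\,.
$$
By \eqref{mubounds}, $1/p\le t\le512/p$. In particular
$\delta t\ge\delta/p\ge128$, so Lemma \ref{sandwich} applies. Since $\mu$ is
nonincreasing,
$$
q(t)\ge\frac{\mu(t)}t\ge\frac bt=(1+\delta)p>p\,.
$$
On the other hand, by \eqref{delta},
$$
q(t)\le\frac{\mu(\delta/p)}{(1-\delta)t}\le\frac{(1+\delta)b}{(1-\delta)t}
=\frac{(1+\delta)^2}{1-\delta}\,p<(1+\eps)p\,.
$$
Thus $p<p(E_t)<(1+\eps)p$. By Lemma \ref{Holder}, $E_t$ is a $\Lambda(p)$ set
and is not a $\Lambda((1+\eps)p)$ set. This proves \eqref{criterion}.

As $p\to0$, both $\mu(\delta/p)$ and $\mu(512/p)$ tend to $\alpha>0$. Hence
$\Delta(p)\to0$, and (a) follows from \eqref{criterion}.

To prove (b), let $F(y)=\log\mu(e^y)$, $y_0=\log128$ and $h=\log(512/\delta)$.
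With the substitution $y=\log(\delta/p)$ we have $\Delta(p)=F(y)-F(y+h)$. For
every $Y>y_0$, by \eqref{mubounds},
$$
\int_{y_0}^Y\big(F(y)-F(y+h)\big)\,dy
=\int_{y_0}^{y_0+h}F(y)\,dy-\int_Y^{Y+h}F(y)\,dy\le h\log256\,.
$$
Letting $Y\to+\infty$ we get
$$
\int_0^{\delta/128}\Delta(p)\,\frac{dp}p\le h\log256\,.
$$
By \eqref{criterion}, $X_\eps$ is contained in the union of the interval
$(\delta/128,2]$ and of the set where $\Delta>\log(1+\delta)$. Chebyshev's
inequality bounds the measure of this union with respect to $dp/p$ by
$$
\log\frac{256}\delta+\frac{\log256}{\log(1+\delta)}\,\log\frac{512}\delta
\le\frac C\eps\log\frac2\eps\,.
$$
The proof is complete.
\end{proof}

\section{Final remarks}

\subsubsection*{Remark 1.}
By \cite{BE} and \cite{Hare1}, a set with $0<p(E)<2$ is not a $\Lambda(p(E))$
set. Since $q(384)\le4/3$ by \eqref{powers} and Proposition \ref{finite}, for
$t\ge384$ the set $E_t$ is a $\Lambda(p)$ set exactly when $p<q(t)$. Theorem
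\ref{main} shows that the self-improvement found in those papers cannot hold
with any fixed factor larger than one on an interval $(0,p_0)$.

\subsubsection*{Remark 2.}
The threshold $p_0(\eps)$ is not effective, because we have no information on
the rate at which $\mu$ converges. Part (b) of Theorem \ref{main} is an
effective substitute: it bounds the size of the exceptional set without
locating it. No attempt has been made to optimize the bounds on $\alpha$.

\subsubsection*{Remark 3.}
The function $q$ is monotone, and \eqref{asymptotics} implies that the relative
size of its jumps tends to zero. We do not know whether it has any jumps. If $q$
were continuous for large $t$, then every sufficiently small positive number
would be the critical exponent of a set of integers. Our argument cannot give
this, since \eqref{powers} uses only integer powers of a polynomial.

\end{document}
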